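\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{titlesec}
\usepackage{hyperref}
\titleformat*{\section}{\scshape\centering\large}
\titleformat*{\subsection}{\bfseries}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Sing}{\mathcal{S}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\tf}{\mathfrak{t}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\LARGE\bf Diffeomorphism finiteness in dimension four\\[2mm] from Perelman's entropy}
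\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Cheeger and Naber proved that normalized Einstein four-manifolds with volume bounded below and diameter bounded above fall into finitely many diffeomorphism types. Their proof rests on the monotonicity of volume, whose parabolic counterpart is the monotonicity of Perelman's entropy. We show that the entropy has the same topological strength: only finitely many closed four-manifolds carry a Ricci flow of unit duration with entropy bounded below and volume bounded above. No curvature bound and no K\"ahler structure is assumed. In particular, among the four-manifolds with volume at least $v$ and diameter at most $D$, those whose Ricci flow extends for unit time in both directions have finitely many diffeomorphism types.
\end{abstract}

\section{Introduction}

A bounded monotone quantity can drop by a definite amount only a bounded number of times. This simple fact often limits how complicated a solution of a geometric equation can be. For the equation
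\[
\Ric=\lambda g,
\]
the relevant quantities are the Bishop--Gromov volume ratio and Colding's monotonic volume \cite{C12}. In dimension four, volume monotonicity controls the smooth topology. Cheeger's finiteness theorem \cite{Ch70} required a bound on the sectional curvature. Anderson and Cheeger \cite{AC91} replaced it with a bound on the Ricci curvature and an integral bound on the full curvature. Cheeger and Naber \cite{CN15} removed the integral bound: closed four-manifolds with $|\Ric|\leq3$, $\Vol\geq v$ and $\diam\leq D$ have finitely many diffeomorphism types.

For the Ricci flow,
\[
\partial_tg=-2\Ric,
\]
the corresponding quantities are Perelman's reduced volume and entropy \cite{Per02}. Perelman obtained the first by applying the Bishop--Gromov comparison to an almost Ricci-flat space of very large dimension. Bustamante and Reiris \cite{BR25} showed that Colding's monotonic volume on the same space converges to the second. A lower bound on the entropy is therefore the parabolic form of a lower bound on the volume, and it is natural to ask whether it also controls the topology. Perelman's space cannot answer this question, since its dimension tends to infinity and the elliptic theorem is four-dimensional.

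Much of the elliptic regularity theory now has a parabolic version, due to Hein and Naber \cite{HN14}, Bamler \cite{B1,B2,B3}, and Fang and Li \cite{FL1,FL2}. Finiteness, however, has been known only under further hypotheses. It holds when the scalar curvature is bounded (see the account in \cite{F26}), a setting in which the time-slices satisfy an $L^2$ curvature bound \cite{BZ17,S20}. Buzano and Yudowitz \cite{BY23} proved a local finiteness theorem for shrinking solitons. The closest result is that of Fluck \cite{F26}, who proved finiteness for noncollapsed Ricci flows on K\"ahler surfaces and recorded the question for general four-dimensional flows as open.

Here we prove finiteness for general four-dimensional Ricci flows.

\subsection{Overview}

We first recall the entropy. Let $g_t$, $t\in I$, be a Ricci flow on a closed manifold $M^4$. For a spacetime point $x$, write $\tf(x)$ for its time. Write its conjugate heat kernel measure at the time $t=\tf(x)-\tau$ as
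\[
d\nu_{x;t}=(4\pi\tau)^{-2}e^{-f}\,dg_t.
\]
Perelman's entropy of this measure and its average, the pointed Nash entropy, are
\[
\mathcal W_x(\tau)=\int_M\big(\tau(|\nabla f|^2+R)+f-4\big)\,d\nu_{x;t},
\qquad
\NN_x(\tau)=\frac1\tau\int_0^\tau\mathcal W_x(\sigma)\,d\sigma .
\]
Both are nonincreasing in $\tau$ and tend to $0$ as $\tau\to0$. We say that the flow has \emph{entropy at least $-Y$} if $\NN_x(\tau)\geq-Y$ whenever it is defined. By Perelman's monotonicity, a flow on $[0,T]$ has this property if its initial metric satisfies $\mu(g_0,\tau)\geq-Y$ for $0<\tau\leq T$.

Our main result, Theorem \ref{main}, is the following. Given $Y$ and $V$, only finitely many closed four-manifolds admit a Ricci flow on an interval $[0,T]$ with
\begin{equation}\label{hyp}
\text{entropy at least }-Y,\qquad \Vol(M,g_{T/2})\leq VT^2 .
\end{equation}
We deduce two statements from it. Theorem \ref{diamvol} gives finiteness for flows on $[-1,1]$ with $\Vol(M,g_0)\geq v$ and $\diam(M,g_0)\leq D$. This is the Cheeger--Naber statement with the Ricci bound replaced by the mere existence of the flow, and it contains the Einstein case of their theorem. Corollary \ref{lifespan} says that, for initial metrics with controlled entropy and volume, complicated topology forces an early singularity.

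The elliptic proof decomposes the manifold into bodies of bounded geometry and conical necks, and proceeds by induction on the order of the group of the neck \cite{AC91,Ba90,CN15}. We borrow this scheme. It does not apply to a given time-slice of a Ricci flow. Such a slice may contain large regions modelled on a very thin $S^2\times\R^2$, and its bubbles are not known to be Ricci-flat.

What the flow offers in exchange is that the underlying manifold does not change with time. We may therefore study each part of it at whichever time is convenient. By the work of Fang and Li \cite{FL2}, at almost every time a limit of four-dimensional flows has only isolated singular points, each with a flat cone $\R^4/\Gamma$ as a tangent flow. We cut out these points at such a time. Inside each piece that was cut out we follow the conical neck down to the scale at which it ends, and blow up. Then we \emph{choose a new time}, adapted to that piece alone. The monotonicity of the entropy shows that, if the new time is late enough, every singular point seen at that time has a strictly smaller group. This closes the induction, without any curvature bound on a time-slice and without identifying the bubbles.

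The analytic input is quoted from \cite{B1,B3,FL1,FL2}; our contribution is the topological argument built on it. The proof uses compactness, so it gives no explicit bound on the number of manifolds. It says nothing about dimensions above four.

Section \ref{prelim} fixes the notation and states the quoted results. Section \ref{necks} defines necks and the domains they enclose, which we call cores. Section \ref{cores} proves that there are finitely many cores, and Section \ref{final} derives the finiteness theorems.

\section{Preliminaries}\label{prelim}

All flows are defined on closed connected four-manifolds. In Sections \ref{prelim}--\ref{cores} we fix $Y$, and all flows have entropy at least $-Y$. This condition is preserved by parabolic rescaling, by translation in time, and by restriction to a smaller time interval.

For spacetime points $x,y$ with $\tf(y)\leq\tf(x)$, set
\[
d(x,y)=\inf_{t\leq\tf(y)}\max\Big\{\sqrt{\tf(x)-t},\ d^{\,g_t}_{W_1}(\nu_{x;t},\nu_{y;t})\Big\},
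\]
where $d_{W_1}$ is the Wasserstein distance. This is the distance $d^*$ of \cite{FL1}. As in that paper, a short initial portion of the time interval, two hundredths of it, is left out of the spacetime. The function $d$ is a metric, it induces the usual topology, it scales like a length, and
\begin{equation}\label{holder}
|\tf(x)-\tf(y)|\leq d(x,y)^2 .
\end{equation}
Balls $B(x,r)$ always refer to $d$. If $r$ is small compared with the time elapsed before $x$, then the spacetime volume of a ball satisfies
\begin{equation}\label{lowervol}
\int\!\!\!\int_{B(x,r)}dg_t\,dt\geq c(Y)\,r^6 ;
\end{equation}
see \cite[Section 3]{FL1} and \cite[Section 6]{B1}.

The next statement collects what we need from \cite[Theorems 1.3, 1.5, 1.9 and Section 7]{FL1} and \cite[Theorems 2.10, 2.11]{B3}. The case of time intervals exhausting $\R$ is the one used in \cite{FL1} to construct tangent flows.

\begin{Theorem}[Bamler, Fang--Li]\label{compactness}
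Let $\XX_i=(M_i,g_{i,t})$ be a sequence of pointed flows whose time intervals are either fixed or exhaust $\R$. After passing to a subsequence, the following hold.
\begin{enumerate}[(a)]
\item The spacetimes, with their metrics $d$ and time functions, converge in the pointed Gromov--Hausdorff sense to a space $(Z,d,\tf)$ whose closed balls are compact.

\item There is a decomposition $Z=\RR\sqcup\Sing$, where the regular part $\RR$ is open and is a smooth Ricci flow spacetime. There are time-preserving embeddings $\phi_i$ of open sets exhausting $\RR$ into $\XX_i$, along which the metrics and the vector fields $\partial_t$ converge smoothly. Points $y_i$ converge to $y\in\RR$ if and only if they eventually lie in the image of $\phi_i$ and $\phi_i^{-1}(y_i)\to y$. If the curvature is uniformly bounded on parabolic neighborhoods of the $y_i$ of a fixed size, then any limit of the $y_i$ is regular.

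\item The Nash entropy $\NN_y(\tau)$ is defined on $Z$, is nonincreasing in $\tau$, and satisfies $\NN_{y_i}(\tau)\to\NN_y(\tau)$ whenever $y_i\to y$. A tangent flow at $y$ is a limit of parabolic blow-ups of $Z$ at $y$. It is also the limit, in the sense of (a) and (b), of the corresponding diagonal blow-ups of the $\XX_i$. Its base point has constant entropy, equal to $\NN_y(0):=\lim_{\tau\to0}\NN_y(\tau)$.

\item If $\NN_y$ is constant on $(0,\infty)$, then $Z\cap\{\tf<\tf(y)\}$ is invariant under parabolic dilations centered at $y$. Hence it is isomorphic to the part $\{\tf<0\}$ of every tangent flow at $y$.
\end{enumerate}
\end{Theorem}

We write $\XX_i\to Z$ for this convergence, and $Z_t$, $\RR_t$ for time-slices. An isomorphism is an isometry that preserves time up to a translation and identifies the regular parts as Ricci flow spacetimes.

Let $\Gamma\subset O(4)$ be a nontrivial finite group acting freely on $S^3$. The \emph{static cone}
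\[
\CC_\Gamma=(\R^4/\Gamma)\times\R
\]
is the constant flow on the flat cone, with its metric $d$. We write $\rho$ for the radial function of $\R^4/\Gamma$. The line $\{\rho=0\}$ is the \emph{axis}, and $o$ is its point at time $0$. The cone is invariant under time translations and parabolic dilations. At a point $p$ of the axis the conjugate heat kernel is $|\Gamma|(4\pi\tau)^{-2}e^{-\rho^2/4\tau}$, so
\begin{equation}\label{coneentropy}
\NN_p(\tau)\equiv-\log|\Gamma| .
\end{equation}
Off the axis, $\NN_p(\tau)\to0$ as $\rho(p)/\sqrt\tau\to\infty$. Only groups with $2\leq|\Gamma|\leq e^Y$ can occur in our limits, and we consider only these. They form finitely many conjugacy classes, so constants that depend on $\Gamma$ may be taken to depend only on $Y$.

The following is contained in \cite[Theorems 1.2, 1.3, 1.5 and the decompositions (1.2), (1.3)]{FL2}. Hausdorff measures refer to $d$.

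\begin{Theorem}[Fang--Li]\label{FLsing}
Let $Z$ be a limit of four-dimensional flows as above. Away from the initial time, $\mathcal H^2(\Sing\cap K)<\infty$ for every compact set $K$. Moreover $\Sing=\Sing^0\cup\Sing_{\rm qc}\cup\Sing_{\rm F}$, where:
\begin{enumerate}[(a)]
\item $\Sing^0$ is countable;
\item for every $\varepsilon>0$, the set $\Sing_{\rm qc}$ is, up to an $\mathcal H^2$-null set, a countable union of measurable sets on each of which $|\tf(x)-\tf(y)|\leq\varepsilon^2d(x,y)^2$;
\item every point of $\Sing_{\rm F}$ has a tangent flow isomorphic to some $\CC_\Gamma$.
\end{enumerate}
\end{Theorem}

The statement is local, so it also applies to limits defined for all times, by restricting the flows to large bounded intervals.

\begin{Definition}
A time $t$ in the interior of the time interval is \emph{good} for $Z$ if $\Sing\cap Z_t$ is finite in every compact set, and each of its points has a tangent flow isomorphic to some $\CC_\Gamma$.
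\end{Definition}

\begin{Lemma}\label{goodtimes}
Almost every time is good.
\end{Lemma}

\begin{proof}
Fix a compact set $K$ away from the initial time and put $E=\Sing\cap K$. For each $k$, cover $E$ by sets of diameters $d_l\leq1/k$ with $\sum_ld_l^2\leq C$, where $C$ does not depend on $k$. Let $n_k(t)$ be the number of these sets whose range of times spans an interval containing $t$. By \eqref{holder}, $\int n_k(t)\,dt\leq C$. Since $\#(E\cap Z_t)\leq\liminf_kn_k(t)$, Fatou's lemma shows that $E\cap Z_t$ is finite for almost every $t$.

The same covering argument shows that if $|\tf(x)-\tf(y)|\leq\varepsilon^2d(x,y)^2$ on a set $A$, then $\tf(A)$ has outer measure at most $C\varepsilon^2\mathcal H^2(A)$. In particular, $\mathcal H^2$-null sets project to null sets of times. Applying this to the pieces in Theorem \ref{FLsing}(b), made disjoint, we see that $\tf(\Sing_{\rm qc}\cap K)$ has outer measure at most $C\varepsilon^2\mathcal H^2(E)$ for every $\varepsilon$. So it is a null set, and so is $\tf(\Sing^0)$. At all other times every singular point in $K$ belongs to $\Sing_{\rm F}$. Now exhaust $Z$ by compact sets.
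\end{proof}

We close the section with a topological fact.

\begin{Lemma}\label{gluing}
Take finitely many compact four-manifolds whose boundary components are spherical space forms. Gluing them along boundary components produces only finitely many diffeomorphism types.
\end{Lemma}

\begin{proof}
The result depends only on which components are paired and on the isotopy classes of the gluing maps. The mapping class group of a three-dimensional spherical space form is finite, because every diffeomorphism is isotopic to an isometry \cite{McC02}.
\end{proof}

\section{Construction of Cores from Conical Necks}\label{necks}

\begin{Definition}\label{defneck}
Let $\delta\in(0,1/10)$. Rescale a flow parabolically so that the length $s$ becomes $1$, and translate time so that $\tf(x)=0$. We say that $x$ is the center of a \emph{$\delta$-neck at scale $s$ with group $\Gamma$} if the rescaled flow is defined on $[-\delta^{-3},\delta^{-3}]$ and there is a map $F$ from $B(o,\delta^{-1})\subset\CC_\Gamma$ to the rescaled spacetime with the following properties.
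\begin{enumerate}[(N1)]
\item $F(o)=x$, and $F$ changes distances and times by at most $\delta$.
\item On $\{\rho>\delta\}$, the map $F$ is a time-preserving smooth embedding. The pullbacks of $g$ and $\partial_t$ are $\delta$-close in $C^{[1/\delta]}$ to those of the cone.
\item Every point of $B(x,\delta^{-1}-1)$ either lies in $F(\{\rho>\delta\})$ or is within distance $\delta$ of $F(\{\rho\leq\delta\})$.
\item $\big|\NN_x(\tau)+\log|\Gamma|\big|\leq\delta$ for $\delta\leq\tau\leq\delta^{-1}$.
\end{enumerate}
The \emph{order} of the neck is $|\Gamma|$. Its \emph{window} is the set of times $t$ with $|t-\tf(x)|\leq3s^2$, measured before rescaling.
\end{Definition}

A choice of $F$ is part of the neck. By restricting $F$, a $\delta'$-neck is a $\delta$-neck whenever $\delta'\leq\delta$. Necks will arise in three ways.

\begin{Lemma}\label{arise}
Fix $\delta\in(0,1/10)$.
\begin{enumerate}[(i)]
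\item Let $x_i$ be the center of a $\delta_i$-neck at scale $1$ with group $\Gamma$, where $\delta_i\to0$. For each fixed $s$ and all large $i$, the point $x_i$ is the center of a $\delta$-neck at scale $s$ with group $\Gamma$.

\item Let $\XX_i\to Z$, with time intervals exhausting $\R$, and let $z_i\to z$. Suppose that $Z\cap\{\tf<t_1\}$ is isomorphic to $\CC_\Gamma\cap\{\tf<t_1\}$, with $z$ on the axis, and that $\tf(z)+\delta^{-2}s^2<t_1$. For large $i$, the point $z_i$ is the center of a $\delta$-neck at scale $s$ with group $\Gamma$.

\item Let $\XX_i\to Z$ and $z_i\to z$, and suppose that $\CC_\Gamma$ is a tangent flow at $z$. There are arbitrarily small $s$ such that, for all large $i$, the point $z_i$ is the center of a $\delta$-neck at scale $s$ with group $\Gamma$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (i), compose the given maps with a dilation of the cone.

For (ii), the ball $B(z,s/\delta)$ lies in $\{\tf<t_1\}$ by \eqref{holder}. Translate the cone in time so that $o$ has time $\tf(z_i)$. Let $F$ be $\phi_i$ on the region $\{\rho>\delta s\}$, and a Gromov--Hausdorff approximation sending $o$ to $z_i$ elsewhere. Conditions (N1)--(N3) hold for large $i$ by Theorem \ref{compactness}(a) and (b). Condition (N4) follows from Theorem \ref{compactness}(c) and \eqref{coneentropy}.

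For (iii), let $s_l\to0$ be scales that produce the tangent flow. If the claim fails, then for each large $l$ there are arbitrarily large $i$ for which $z_i$ is not such a center at scale $s_l$. A diagonal sequence of these blow-ups converges to $\CC_\Gamma$ by Theorem \ref{compactness}(c). This contradicts (ii).
\end{proof}

For a time $t$ in the window of a neck, let $\Sigma_t\subset M$ be the image under $F$ of the hypersurface $\{\rho=1\}$ at the corresponding time. It is diffeomorphic to $S^3/\Gamma$. We call the side of $\Sigma_t$ on which $\rho<1$ its \emph{inner side}.

\begin{Proposition}\label{core}
There are $\delta_0=\delta_0(Y)>0$ and $C_0=C_0(Y)$ with the following property. Let $x$ be the center of a $\delta_0$-neck at scale $s$, and let $t$ be in its window. Then $\Sigma_t$ bounds, on its inner side, a compact connected domain $U_t\subset M$, and
\begin{equation}\label{corebound}
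U_t\times\{t\}\subset B(x,C_0s).
\end{equation}
If $t=\tf(x)$, then $U_t\times\{t\}$ contains every point of $M\times\{t\}$ within distance $s/C_0$ of $x$. The diffeomorphism type of $U_t$ does not depend on $t$.
\end{Proposition}

\begin{proof}
We may assume that $s=1$ and $\tf(x)=0$. In the cone, put $A_t=\{\rho\leq3/4\}\times\{t\}$. Choose $\eta=\eta(Y)\in(0,1)$ so that the $2\eta$-neighborhood of $A_t$ lies in $\{\rho<7/8\}$. Take $\delta_0$ much smaller than $\eta^2$, and define the open set
\[
E=\{y\in M\times\{t\}:\dist(y,F(A_t))<\eta\}.
\]
By (N1), $E$ does not meet $F(\{7/8\leq\rho\leq2\}\times\{t\})$.

Let $y$ be a point of the frontier of $E$ in $M\times\{t\}$, so that $\dist(y,F(A_t))=\eta$. Suppose that $y$ were within $\delta_0$ of a point $F(p)$ with $\rho(p)\leq\delta_0$. Then $|\tf(p)-t|\leq2\delta_0$, so $p$ would be within $C\sqrt{\delta_0}$ of the point of the axis at time $t$. This would give $\dist(y,F(A_t))\leq C\sqrt{\delta_0}<\eta$, which is false. By (N3), therefore, $y=F(p)$ with $\rho(p)>\delta_0$ and $\tf(p)=t$. Since $p\notin A_t$ and $\dist(p,A_t)<2\eta$, we have $3/4<\rho(p)<7/8$.

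It follows that
\[
U_t\times\{t\}:=E\cup F\big(\{1/2\leq\rho\leq1\}\times\{t\}\big)
\]
is closed. It is open at each of its points outside $\Sigma_t$, and it misses the outer collar $F(\{1<\rho\leq2\}\times\{t\})$. Thus $U_t$ is a compact domain with boundary $\Sigma_t$, lying on the inner side. Since $M$ is connected, every component of $U_t$ has nonempty boundary. Since $\Sigma_t$ is connected, so is $U_t$.

The two inclusions follow from (N1) and the definition of $E$. Finally, the hypersurfaces $\Sigma_t$ form a smooth isotopy in $M$. An ambient isotopy extending it carries inner sides to inner sides.
\end{proof}

We call $U_t$ the \emph{core} of the neck. Because $M$ is connected, it is the only compact domain bounded by $\Sigma_t$ on the inner side. The next proposition shows that passing to a nearby neck at half the scale does not change the core.

\begin{Proposition}\label{nested}
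After decreasing $\delta_0$, the following holds. Let $x$ and $x'$ be centers of $\delta_0$-necks at scales $s$ and $s/2$, with $d(x,x')\leq s$. Let $t$ lie in both windows, and let $U_t$ and $U'_t$ be the two cores. Then $U_t$ is obtained from $U'_t$ by attaching a collar. In particular, the cores are diffeomorphic.
\end{Proposition}

\begin{proof}
Suppose not. Take counterexamples $x_i,x'_i,t_i$ with $s=1$, $\tf(x_i)=0$ and neck parameters $\delta_i\to0$. We may assume that the two groups $\Gamma$ and $\Gamma'$ are fixed and that $t_i$ converges. Let $F_i$ and $F'_i$ be the maps of the necks. Compose $F'_i$ with a dilation, so that both maps are almost isometric for the same metric $d$. Then $\partial U'_{t_i}$ is the image of $\{\rho=1/2\}$ under $F'_i$.

By (N1) and (N3), both maps are pointed Gromov--Hausdorff approximations of $\XX_i$, with base points at distance at most $1$. Along a subsequence, the composition of $F'_i$ with an approximate inverse of $F_i$ therefore converges to a surjective isometry
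\[
\Psi:\CC_{\Gamma'}\to\CC_\Gamma,
\]
which preserves time up to a translation. On each time-slice, $\Psi$ is a homeomorphism $\R^4/\Gamma'\to\R^4/\Gamma$. The vertex is the only non-manifold point of these cones, so $\Psi$ maps the axis onto the axis.

By (N3), the transition maps $F_i^{-1}\circ F'_i$ are then defined on any given compact subset of $\{\rho>0\}$ for large $i$. On time-slices they are isometries between Riemannian metrics that converge smoothly to the flat ones. Hence they converge smoothly, and $\Psi$ restricts on each slice to a Riemannian isometry of the punctured cones. Such an isometry preserves $\rho$, which is the distance to the point added by metric completion.

Consequently, in the chart $F_i$ the hypersurface $\partial U'_{t_i}$ converges smoothly to $\{\rho=1/2\}$, and its inner side corresponds to $\rho<1/2$. For large $i$ it is a radial graph, so the region between it and $\{\rho=1\}$ is a product. Removing this product from $U_{t_i}$ leaves a compact domain bounded by $\partial U'_{t_i}$ on its inner side. That domain is $U'_{t_i}$, a contradiction.
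\end{proof}

We fix this $\delta_0$ from now on. We also need to know that the boundaries of cores behave well in limits.

\begin{Lemma}\label{boundary}
Let $\XX_i\to Z$. Let $x_i$ be centers of $\delta_0$-necks at a fixed scale $s$, at bounded distance from the base points, and let $t$ lie in all their windows. Denote by $\Sigma_i$ the boundaries of the cores at time $t$. Along a subsequence, the hypersurfaces $\phi_i^{-1}(\Sigma_i)$ are defined and converge in $C^1$, as embeddings, to a closed embedded hypersurface of $\RR_t$.
\end{Lemma}

\begin{proof}
We may assume that the group is fixed. Let $A$ be the annulus $\{1/2\leq\rho\leq2\}$ at the time corresponding to $t$. By (N2), the curvature is uniformly bounded on parabolic neighborhoods of a fixed size around the points of $F_i(A)$. By Theorem \ref{compactness}(b), the embeddings $G_i=\phi_i^{-1}\circ F_i|_A$ are defined for large $i$ and take values in a fixed compact subset of $\RR_t$.

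Each $G_i$ is an isometry from $F_i^*g_{i,t}$ to $\phi_i^*g_{i,t}$. Both families of metrics are uniformly positive and bounded in $C^3$. So a subsequence of the $G_i$ converges in $C^2$ to a local diffeomorphism $G$. A local diffeomorphism that is a $C^1$ limit of injective maps between manifolds of equal dimension is injective on the interior of its domain. Now restrict $G$ to $\{\rho=1\}$.
\end{proof}

\section{Finiteness of the Cores from the Monotonicity of the Entropy}\label{cores}

For an integer $q\geq2$, consider the following statement.
\begin{quote}
$(\mathrm F_q)$\quad There is $\delta_q\in(0,\delta_0]$ such that the cores of all $\delta_q$-necks of order $q$, in all flows with entropy at least $-Y$, have finitely many diffeomorphism types.
\end{quote}
We first show how these statements control a bounded domain at a good time.

\begin{Proposition}\label{cutting}
Let $\XX_i\to Z$ and let $t$ be a good time for $Z$. Let $W_i\subset M_i$ be either the whole of $M_i$ for every $i$, or the core at time $t$ of a $\delta_0$-neck at a fixed scale for every $i$. Assume that:
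\begin{enumerate}[(a)]
\item the sets $W_i\times\{t\}$ lie within a fixed distance of the base points;
\item every singular point of $Z_t$ has a tangent flow $\CC_\Gamma$ for which $(\mathrm F_{|\Gamma|})$ holds.
\end{enumerate}
Then infinitely many of the $W_i$ are diffeomorphic to one another.
\end{Proposition}

\begin{proof}
We pass to subsequences freely. By (a), we may assume that $W_i\times\{t\}$ converges in the Hausdorff sense to a compact set $K\subset Z_t$. By Lemma \ref{boundary}, we may assume that $\partial W_i$, if it is nonempty, converges to a closed hypersurface $\Sigma\subset\RR_t$.

Since $t$ is good, $K$ contains finitely many singular points $z_1,\dots,z_k$. Let $\CC_{\Gamma_a}$ be the tangent flow at $z_a$ given by (b), and let $q_a=|\Gamma_a|$. Choose points $z_{a,i}\in W_i\times\{t\}$ converging to $z_a$. By Lemma \ref{arise}(iii), there are scales $s_a$, independent of $i$, such that $z_{a,i}$ is the center of a $\delta_{q_a}$-neck of order $q_a$ at scale $s_a$ for all large $i$. We take the $s_a$ so small that the balls $B(z_a,2C_0s_a)$ are disjoint from each other and from $\Sigma$.

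Let $U_{a,i}$ be the cores of these necks at time $t$. By \eqref{corebound}, for large $i$ they are disjoint from each other and from $\partial W_i$. Each of them is connected and contains a point of $W_i$, so it lies in the interior of $W_i$. By $(\mathrm F_{q_a})$, we may assume that the diffeomorphism type of $U_{a,i}$ does not depend on $i$.

Consider the remaining domain
\[
W'_i=W_i\setminus\bigcup_{a=1}^k\operatorname{int}U_{a,i}.
\]
By Proposition \ref{core}, a limit of points of $W'_i\times\{t\}$ lies in $K$ at distance at least $s_a/C_0$ from each $z_a$. It is therefore regular. By Theorem \ref{compactness}(b), for large $i$ the domains $D_i=\phi_i^{-1}(W'_i\times\{t\})$ are defined and lie in a fixed compact subset $K'$ of the smooth manifold $\RR_t$.

By Lemma \ref{boundary}, we may assume that the boundary components of $D_i$ converge in $C^1$ to embedded hypersurfaces. These are disjoint by the choice of the $s_a$. For large $i$, we can therefore move $\partial D_i$ onto one fixed smooth hypersurface $\Sigma'$ by an isotopy of $\RR_t$ supported in a fixed compact set. After enlarging $K'$, the isotopy carries $D_i$ to the closure of a union of components of $\RR_t\setminus\Sigma'$ that meet $K'$. There are finitely many such unions. Hence we may assume that all the $W'_i$ are diffeomorphic.

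Each $W_i$ is now obtained by gluing the same $k+1$ manifolds along spherical space forms. Lemma \ref{gluing} completes the proof.
\end{proof}

We come to the main step. The time called $t^*_i$ in the proof is the new time mentioned in the introduction.

\begin{Theorem}\label{finitecores}
The statement $(\mathrm F_q)$ holds for every $q\geq2$.
\end{Theorem}

\begin{proof}
We use induction on $q$. Assume that $(\mathrm F_{q'})$ holds for $2\leq q'<q$; for $q=2$ this assumption is empty. Suppose that $(\mathrm F_q)$ fails. Then there are flows $\XX_i$ and centers $x_i$ of $\delta_i$-necks of order $q$, with $\delta_i\to0$, whose cores are pairwise non-diffeomorphic. We may assume that the necks have scale $1$ and a fixed group, that $\tf(x_i)=0$, and that $\XX_i$ converges with base points $x_i$.

We fix two constants. First choose $\kappa=\kappa(Y)\in(0,1)$ such that, in each cone $\CC_\Gamma$,
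\begin{equation}\label{kappa}
\NN_p(\kappa^2)>-\tfrac12\log2\qquad\text{if $p$ is at distance at least $1/2$ from the axis.}
\end{equation}
Then choose $\delta\leq\min\{\delta_0,\kappa^2\}$. Since $\delta<1/10$, we also have $\delta<\frac12\log2$. Both constants are independent of $i$.

\medskip
\noindent\emph{Step 1: following the neck to its end.}
By Lemma \ref{arise}(i), there are integers $j_i\to\infty$ such that $x_i$ is the center of a $\delta$-neck of order $q$ at each scale $2^{-j}$ with $0\leq j\leq j_i$. Put $x_i^j=x_i$ for these $j$, keeping the original neck when $j=0$. For as long as it is possible, continue the sequence by choosing a center $x_i^{j+1}$ of a $\delta$-neck of order $q$ at scale $2^{-j-1}$ with
\begin{equation}\label{chain}
d(x_i^j,x_i^{j+1})\leq2^{-j}.
\end{equation}

The process must stop. Indeed, all these points lie in the compact set $M_i\times[-2,2]$, on which $\NN_x(\tau)\to0$ uniformly as $\tau\to0$ because the flow is smooth. On the other hand, (N4) gives $\NN_{x_i^j}(4^{-j})\leq-\frac12\log2$.

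Let $J_i\geq j_i$ be the last index, and put
\[
y_i=x_i^{J_i},\qquad\lambda_i=2^{-J_i}.
\]
Then $\lambda_i\to0$, and $d(x_i,y_i)\leq2^{1-j_i}\to0$ by \eqref{chain}. By construction,
\begin{equation}\label{maximal}
\begin{gathered}
\text{no point within distance $\lambda_i$ of $y_i$ is the center}\\
\text{of a $\delta$-neck of order $q$ at scale $\lambda_i/2$.}
\end{gathered}
\end{equation}

\medskip
\noindent\emph{Step 2: the entropy of the blow-up.}
Let $\XX'_i$ be the flow $\XX_i$, rescaled so that $\lambda_i$ becomes $1$ and translated so that $y_i$ has time $0$. Along a subsequence, $\XX'_i\to Z'$ and $y_i\to y\in Z'_0$. We claim that
\begin{equation}\label{entropybound}
\NN_z(\tau)\geq-\log q\qquad\text{for all }z\in Z'\text{ and }\tau>0 .
\end{equation}
To see this, let $z_i\to z$. In the original flows $\XX_i$ we have $d(z_i,y_i)=O(\lambda_i)$, and hence $d(z_i,x_i)\to0$. So $z_i$ and $x_i$ have the same limit there. Theorem \ref{compactness}(c) and (N4) give
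\[
\lim_{i\to\infty}\NN_{z_i}(1)=\lim_{i\to\infty}\NN_{x_i}(1)=-\log q .
\]
By monotonicity, $\NN_{z_i}(\lambda_i^2\tau)\geq\NN_{z_i}(1)$ for large $i$. The left side converges to $\NN_z(\tau)$, which proves \eqref{entropybound}.

\medskip
\noindent\emph{Step 3: at a late good time the groups are smaller.}
Using Lemma \ref{goodtimes}, choose a good time
\[
t'\in(\delta^{-2},2\delta^{-2})
\]
for $Z'$. Let $z\in Z'_{t'}$ be a singular point, with tangent flow $\CC_{\Gamma'}$. We claim that $|\Gamma'|<q$.

By Theorem \ref{compactness}(c), \eqref{coneentropy} and \eqref{entropybound},
\[
-\log|\Gamma'|=\NN_z(0)\geq\NN_z(\tau)\geq-\log q\qquad\text{for all }\tau>0 .
\]
Thus $|\Gamma'|\leq q$. Suppose that equality holds. Then $\NN_z$ is constant. By Theorem \ref{compactness}(d), $Z'\cap\{\tf<t'\}$ is isomorphic to $\CC_{\Gamma'}\cap\{\tf<t'\}$.

The point $y$ lies in this part of $Z'$. Applying (N4) at $y_i$ and passing to the limit, we get
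\[
\NN_y(\kappa^2)\leq-\log q+\delta<-\tfrac12\log2 .
\]
By \eqref{kappa}, there is a point $z'$ on the axis with $d(y,z')<1/2$. Its time is less than $1/4$, so $\tf(z')+\delta^{-2}/4<t'$. Choose $z'_i\to z'$. By Lemma \ref{arise}(ii), for large $i$ the point $z'_i$ is the center of a $\delta$-neck of order $q$ at scale $1/2$ in $\XX'_i$. It also lies within distance $1$ of $y_i$. Undoing the rescaling, we contradict \eqref{maximal}. This proves the claim.

\medskip
\noindent\emph{Step 4: moving the core to that time.}
Fix an integer $m$ with $4^m\geq2\delta^{-2}$. For large $i$ we have $J_i>m$. In the original flow, the time $t'$ corresponds to
\[
t^*_i=\tf(y_i)+\lambda_i^2t'.
\]
For $0\leq j\leq J_i-m$, the inequalities \eqref{holder} and \eqref{chain} give
\[
|t^*_i-\tf(x_i^j)|\leq\lambda_i^2t'+\sum_{l=j}^{J_i-1}4^{-l}\leq4^{-j}+\tfrac43\,4^{-j}<3\cdot4^{-j}.
\]
So $t^*_i$ lies in the window of each of these necks. Let $U_i^j$ be their cores at time $t^*_i$. By Proposition \ref{core}, $U_i^0$ is diffeomorphic to the core we started with. By Proposition \ref{nested},
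\[
U_i^0\cong U_i^1\cong\dots\cong U_i^{J_i-m}=:W_i .
\]

Now view $W_i$ in the rescaled flow $\XX'_i$. There it is the core, at time $t'$, of a $\delta_0$-neck at the fixed scale $2^m$. The center of this neck is within distance $2^{m+1}$ of $y_i$. By \eqref{corebound}, hypothesis (a) of Proposition \ref{cutting} holds. By Step 3 and the induction hypothesis, so does (b). Therefore infinitely many of the $W_i$ are diffeomorphic. This contradicts the choice of the necks.
\end{proof}

\section{Derivation of the Finiteness Theorems}\label{final}

\begin{Theorem}\label{main}
Let $Y,V<\infty$. Up to diffeomorphism, only finitely many closed connected four-manifolds $M$ admit a Ricci flow $g_t$ on some interval $[0,T]$ with entropy at least $-Y$ and $\Vol(M,g_{T/2})\leq VT^2$.
\end{Theorem}

\begin{proof}
By rescaling, we may take $T=1$. Suppose that there are infinitely many such flows $\XX_i$, on pairwise non-diffeomorphic manifolds $M_i$.

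The maximum principle gives $R\geq-2/t$. Since $\frac d{dt}\Vol=-\int R\,dg_t$, it follows that $\Vol(M_i,g_{i,t})\leq4V$ for $t\in[1/2,1]$. Restrict the flows to $[1/2,1]$ and fix a small universal $r>0$. By \eqref{lowervol}, the number of disjoint balls of radius $r$ centered in $M_i\times[3/5,1]$ is bounded in terms of $Y$ and $V$. Hence this set is covered by a bounded number of balls of radius $2r$. It is connected, so its $d$-diameter is bounded independently of $i$.

Choose base points in $M_i\times[3/5,1]$ and pass to a subsequence with $\XX_i\to Z$. By Lemma \ref{goodtimes}, there is a good time $t\in(3/5,1)$. Apply Proposition \ref{cutting} with $W_i=M_i$. Hypothesis (a) is the diameter bound, and hypothesis (b) is Theorem \ref{finitecores}. We conclude that infinitely many of the $M_i$ are diffeomorphic, a contradiction.
\end{proof}

\begin{Remark}
Neither bound in \eqref{hyp} can be omitted. The product flows on $(S^3/\mathbb Z_k)\times S^1$, with fixed radii, exist on a common time interval and have bounded volume. The finite covers of a closed hyperbolic four-manifold carry immortal flows whose entropy is bounded below on $[0,1]$. Each family contains infinitely many diffeomorphism types.
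\end{Remark}

The entropy hypothesis can be traded for the hypotheses of the elliptic theorem. We use two estimates of Bamler for closed four-dimensional flows.
\begin{itemize}
\item \cite[Theorem 8.1]{B1}. Suppose that the flow is defined on $[t-r^2,t]$ and that $R\geq-\Lambda r^{-2}$ there. For $A\geq1$, the $g_t$-ball of radius $Ar$ around $p$ has volume at most $C(\Lambda,A)\,e^{\NN_{(p,t)}(r^2)}r^4$.

\item \cite[Theorem 5.9]{B1}. For fixed $s$, the function $\NN^*_s(p,t)=\NN_{(p,t)}(t-s)$ satisfies $(\partial_t-\Delta)\NN^*_s\geq-2/(t-s)$ for $t>s$.
\end{itemize}

\begin{Theorem}\label{diamvol}
Let $v>0$ and $D<\infty$. Up to diffeomorphism, only finitely many closed connected four-manifolds $M$ admit a Ricci flow $g_t$, $t\in[-1,1]$, with
\[
\Vol(M,g_0)\geq v,\qquad\diam(M,g_0)\leq D .
\]
\end{Theorem}

\begin{proof}
The maximum principle gives $R\geq-2/(t+1)$, so $R\geq-4$ on $[-1/2,1]$. Apply the first estimate with $t=0$, with $r^2=1/2$, and with a ball that contains $M$. For every $p\in M$ we get
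\[
v\leq\Vol(M,g_0)\leq C(D)\,e^{\NN_{(p,0)}(1/2)}\leq C(D).
\]
Thus $\Vol(M,g_0)\leq C(D)$, and $\NN^*_{-1/2}(\cdot,0)\geq-Y_0$ for some $Y_0=Y_0(v,D)$.

By the second estimate and the maximum principle,
\[
\NN^*_{-1/2}(\cdot,t)\geq-Y_0-2\log(2t+1)\geq-Y_0-2\log3\qquad\text{for }t\in[0,1].
\]
Since the Nash entropy is monotone in $\tau$, the flow restricted to $[0,1]$ has entropy at least $-Y_0-2\log3$. Finally, $R\geq-2$ on $[0,1]$ gives $\Vol(M,g_{1/2})\leq e\,C(D)$. Theorem \ref{main} now applies.
\end{proof}

An Einstein metric with $\Ric=\lambda g$ and $|\lambda|<1/2$ generates the flow $(1-2\lambda t)g$ on $[-1,1]$. After a fixed rescaling, Theorem \ref{diamvol} therefore contains the Einstein case of \cite{CN15}. The forward half of the time interval is used in the proof, to find a good time at which the volume is under control. We do not know whether finiteness persists if the diameter is bounded only at the final time of the flow.

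We end with the consequence for the lifespan of the flow.

\begin{Corollary}\label{lifespan}
Let $(M_i,g_i)$ be closed connected four-manifolds, pairwise non-diffeomorphic, with
\[
R_{g_i}\geq-1,\qquad\Vol(M_i,g_i)\leq V,\qquad\mu(g_i,\tau)\geq-Y\quad\text{for }0<\tau\leq1 .
\]
Then the maximal existence time of the Ricci flow starting at $g_i$ tends to $0$.
\end{Corollary}

\begin{proof}
Otherwise, infinitely many of the flows exist on a common interval $[0,T]$ with $T\leq1$. They have entropy at least $-Y$ by Perelman's monotonicity. The bound $R\geq-1$ is preserved, so their volumes at time $T/2$ are at most $e^{1/2}V$. This contradicts Theorem \ref{main}.
\end{proof}

\end{document}
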